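\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cs}{cs}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}

\title[Representations with prescribed boundary values]{On representations of $3$--manifold groups with prescribed boundary values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

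\begin{abstract}
Let $M$ be an irreducible $3$--manifold and let $F\subset\partial M$ be a connected surface. We prove that $\pi_1(F)$ generates $\pi_1(M)$ if and only if every $\SO(3)$--representation of $\pi_1(M)$ is determined by its restriction to $F$. If $M$ is hyperbolic with connected totally geodesic boundary, we find two distinct $\SU(2)$--representations that agree on all of $\partial M$. This follows from a lower bound on the number of Chern--Simons invariants of a closed $3$--manifold with non-zero Thurston norm. We also extend the theorem of Xie and Zhang on meridian-traceless representations from links to balanced tangles.
\end{abstract}

\maketitle

\section{Introduction}

Gauge theory produces representations of $3$--manifold groups in $\SU(2)$ and $\SO(3)$, and one would like to know how much of the group these representations see. The basic problem of this kind is the following.

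\begin{Question}[{\cite[3.105(A)]{Kirby}}]\label{q_main}
Does the fundamental group of every integer homology $3$--sphere other than $S^3$ have an irreducible representation in $\SU(2)$?
\end{Question}

For homology spheres it makes no difference to ask instead for a non-trivial representation in $\SO(3)$. The answer is known to be positive for surgeries on knots in $S^3$ \cite{KM04} and for toroidal homology spheres \cite{LPZ}, among others. It is always positive if $\SU(2)$ is replaced by $\SL(2,\bC)$ \cite{Zentner}.

For manifolds with boundary, Kronheimer and Mrowka showed that the group of every non-trivial knot in $S^3$ has an irreducible $\SU(2)$--representation sending the meridian to a traceless matrix \cite[Corollary 7.17]{KM10}. Xie and Zhang treated all links.

\begin{Theorem}[{\cite{XZ}}]\label{thm_XZ}
The group of a link $L\subset S^3$ has no irreducible meridian-traceless $\SU(2)$--representation exactly when $L$ is the unknot, the Hopf link, or a connected sum of Hopf links.
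\end{Theorem}

A representation of a knot group is irreducible exactly when some other conjugate of it agrees with it on the boundary torus. Similarly, Question \ref{q_main} asks for two distinct representations of a punctured homology sphere that agree on the boundary sphere. This suggests a relative form of the question. If a surface $F\subset\partial M$ does not carry $\pi_1(M)$, are there two distinct representations that agree on $F$? Our main result answers this for all irreducible $M$ and all $F$. Manifolds are compact, connected and oriented unless stated otherwise, and representations are not taken up to conjugacy.

\begin{Theorem}\label{thm_main}
Let $M$ be an irreducible $3$--manifold and let $F\subset\partial M$ be a compact connected surface, possibly a whole boundary component. Then the restriction map
\begin{equation}\label{eq_res}
\Hom(\pi_1(M),\SO(3))\to\Hom(\pi_1(F),\SO(3))
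\end{equation}
is injective if and only if $\pi_1(F)\to\pi_1(M)$ is surjective.
\end{Theorem}

For example, an irreducible $3$--manifold with connected boundary is a handlebody if and only if its $\SO(3)$--representations are determined by their boundary values. It also follows that the relative question can only fail because of a closed summand.

\begin{Corollary}\label{cor_main}
Let $M$ be a $3$--manifold with no sphere in its boundary, and let $F$ be as above. Then \eqref{eq_res} is injective if and only if $M=M_0\#Y$, where $M_0$ is irreducible, $F\subset \partial M_0$, the map $\pi_1(F)\to\pi_1(M_0)$ is surjective, and $Y$ is an integer homology sphere with no irreducible $\SU(2)$--representation.
\end{Corollary}

The corresponding statement for $\SU(2)$ is harder, because a non-trivial $w_2$ can no longer be used to force two representations apart. We prove it in the following case.

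\begin{Theorem}\label{thm_SU2}
Let $M$ be an irreducible $3$--manifold with connected incompressible boundary. Suppose that $H_2(M,\partial M;\bQ)$ is not spanned by properly embedded annuli. Then $\pi_1(M)$ has two distinct $\SU(2)$--representations with the same restriction to $\pi_1(\partial M)$.
\end{Theorem}

The hypothesis holds for every hyperbolic manifold with connected totally geodesic boundary, and for the exterior of every non-trivial knot in $S^3$.

Theorem \ref{thm_SU2} comes from a result about closed manifolds. Write $R(Y)=\Hom(\pi_1(Y),\SU(2))$, let $\mathbb{E}\to R(Y)\times Y$ be the tautological family of flat bundles, and let $\cs:R(Y)\to\bR/\bZ$ be the Chern--Simons invariant. For a closed oriented surface $S\subset Y$, put
$$\mu(S)=c_2(\mathbb{E})/[S]\in H^2(R(Y);\bQ).$$

\begin{Theorem}\label{thm_cs}
Let $Y$ be a closed irreducible $3$--manifold. Let $S\subset Y$ be a connected surface of genus at least $2$ that realizes the Thurston norm of its homology class. If $\mu(S)=0$, then $\cs$ takes at least four distinct values on $R(Y)$.
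\end{Theorem}

No non-degeneracy assumption is made on $R(Y)$. Our last result is the relative form of Theorem \ref{thm_XZ}. The terms are explained in Section \ref{sec_main}. A decorated braid is a braid with a tree of Hopf-linked unknots, possibly empty, attached to each strand.

\begin{Theorem}\label{thm_tangle}
Let $(M,T,F)$ be a balanced tangle with $M$ irreducible. The meridian-traceless $\SU(2)$--representations of $\pi_1(M-T)$ are determined up to signs by their restrictions to $F-T$ if and only if $(M,T,F)$ is a decorated braid.
\end{Theorem}

When $M$ is a ball and $F$ is a disk meeting $T$ once, this is Theorem \ref{thm_XZ}, which is used in the proof.

\begin{remark}
These results do not settle Question \ref{q_main}. By Corollary \ref{cor_main}, that question is exactly what is needed to remove the irreducibility hypothesis from Theorem \ref{thm_main}. We also do not know whether the hypothesis on annuli can be removed from Theorem \ref{thm_SU2}.
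\end{remark}

\begin{remark}
Boundary subgroups are known to be detected by finite quotients \cite{LN}, and Friedl and Vidussi used finite quotients to recognize products \cite{FV}. There the target group depends on the manifold, whereas here it is fixed. Products and braids are detected by the rank of instanton homology \cite{KM10,GL,XZtangle}, but a lower bound on the rank does not give distinct representations when critical points are degenerate. A non-vanishing theorem for admissible links, close to Proposition \ref{prop_traceless} below, is proved in \cite[Section 6]{DS}.
\end{remark}

All the proofs begin by doubling $M$ along $F$. A representation of the double is a pair of representations of $\pi_1(M)$ that agree on $F$, so the task is to find one that does not factor through the folding map. For Theorems \ref{thm_main} and \ref{thm_tangle} we obtain it from the existence theorem for flat $\SO(3)$--connections in \cite{KM04}. For Theorem \ref{thm_cs} we embed $Y$ in a symplectic $4$--manifold, as in \cite{KM04}, and evaluate Donaldson invariants on many parallel copies of $S$. If $\mu(S)=0$, each copy forces the instanton to spend energy nearby, while the dimension formula allows only a quarter of a unit per copy. Comparing degree with quantized energy in this way is an idea from cup-length estimates in symplectic geometry \cite{Floer}.

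Section \ref{sec_main} deduces the results from Theorem \ref{thm_cs} and two propositions. Section \ref{sec_rep} constructs the representations that we need, and Section \ref{sec_top} uses them to prove the two propositions. Theorem \ref{thm_cs} is proved in Section \ref{sec_cs}.

\section{The main results}\label{sec_main}

A \emph{tangle} is a triple $(M,T,F)$, where $T$ is a properly embedded compact $1$--manifold in a $3$--manifold $M$, and $F\subset\partial M$ is a compact connected surface with $\partial F\cap T=\emptyset$. We allow $T$ to be empty or to have closed components. Let $F'$ be the closure of $\partial M-F$. Fundamental groups are based in $F-T$. A representation $\pi_1(M-T)\to\SU(2)$ is \emph{meridian-traceless} if every meridian of $T$ has traceless image.

\begin{Definition}
A tangle is \emph{rigid} if any two meridian-traceless representations that agree on $\pi_1(F-T)$ agree up to signs, meaning that they induce the same homomorphism to $\SO(3)$.
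\end{Definition}

The following result is proved in Section \ref{sec_disks}.

\begin{Proposition}\label{prop_disks}
Let $(M,T,F)$ be a rigid tangle with $M$ irreducible. Let $\alpha_1,\dots,\alpha_r$ be disjoint properly embedded arcs in $F'-T$. Then there are disjoint properly embedded disks $\Delta_1,\dots,\Delta_r$ in $M-T$ with $\partial\Delta_i=\alpha_i\cup\beta_i$, where the $\beta_i$ are properly embedded arcs in $F-T$.
\end{Proposition}

When $T=\emptyset$, we call the pair $(M,F)$ \emph{determined} if \eqref{eq_res} is injective. A determined pair is rigid. It also satisfies
\begin{equation}\label{eq_H1}
H_1(M,F;\bZ)=0,
\end{equation}
since otherwise some non-trivial homomorphism $\pi_1(M)\to\SO(2)$ would be trivial on $\pi_1(F)$. The next result is proved in Section \ref{sec_closed}.

\begin{Proposition}\label{prop_closed}
Let $M$ be irreducible, and let $\Sigma$ be an incompressible component of $\partial M$ of positive genus. If $(M,\Sigma)$ is determined, then $M\cong\Sigma\times[0,1]$.
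\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Surjectivity on $\pi_1$ clearly implies that \eqref{eq_res} is injective. Conversely, suppose $(M,F)$ is determined, and let $\Sigma$ be the boundary component containing $F$. If $F\neq\Sigma$, choose disjoint arcs $\alpha_i$ cutting $F'\cap\Sigma$ into disks. The fundamental group of $F\cup\bigcup\alpha_i$ surjects onto $\pi_1(\Sigma)$. By Proposition \ref{prop_disks}, each $\alpha_i$ is homotopic in $M$ into $F$ relative to its endpoints. So $\pi_1(F)$ and $\pi_1(\Sigma)$ have the same image in $\pi_1(M)$, and we may assume that $F=\Sigma$.

We use induction on the genus of $\Sigma$. If $\Sigma$ is a sphere, then $M$ is a ball. If $\Sigma$ has positive genus and is incompressible, then Proposition \ref{prop_closed} applies. Otherwise let $\Delta$ be a compressing disk for $\Sigma$. There are two cases.

Case 1: $\Delta$ separates $M$. Then $M$ is a boundary connected sum of irreducible manifolds $M_1$ and $M_2$, and $\Sigma=\Sigma_1\#\Sigma_2$ with both $\Sigma_i$ of smaller genus. We have $\pi_1(M)=\pi_1(M_1)*\pi_1(M_2)$, and the image of $\pi_1(\Sigma)$ is generated by the images of the $\pi_1(\Sigma_i)$. Extending representations trivially over the other factor shows that each $(M_i,\Sigma_i)$ is determined. The induction hypothesis gives the result.

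Case 2: $\Delta$ does not separate $M$. Then $\partial\Delta$ does not separate $\Sigma$, since otherwise intersection with $\Delta$ would contradict \eqref{eq_H1}. Cutting along $\Delta$ gives a pair $(M_1,\Sigma_1)$ of smaller genus with $\pi_1(M)=\pi_1(M_1)*\langle t\rangle$, where $t$ is a loop in $\Sigma$. The image of $\pi_1(\Sigma)$ is generated by $t$ and the image of $\pi_1(\Sigma_1)$. Thus $(M_1,\Sigma_1)$ is determined, and we again conclude by induction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
Write $M=M_0\#Y$, where $M_0$ is the prime summand whose boundary contains $F$. Then $M_0$ is irreducible and $\pi_1(M)=\pi_1(M_0)*\pi_1(Y)$. So $(M,F)$ is determined if and only if $(M_0,F)$ is determined and $\pi_1(Y)$ has no non-trivial $\SO(3)$--representation. The second condition forces $H_1(Y;\bZ)=0$. As $\partial Y$ contains no sphere, $Y$ is then closed and is a homology sphere. For a homology sphere, the second condition says that there is no irreducible $\SU(2)$--representation. Now apply Theorem \ref{thm_main} to $M_0$.
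\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_SU2} assuming Theorem \ref{thm_cs}]
Suppose that $\SU(2)$--representations of $\pi_1(M)$ are determined by their restrictions to $\partial M$. Let $Y$ be the double of $M$, which is irreducible, and let $f:Y\to M$ be the folding map. By van Kampen's theorem, $f^*:R(M)\to R(Y)$ is a continuous bijection of compact spaces. It is therefore a homeomorphism, and the family $\mathbb{E}$ is pulled back from $R(M)\times M$.

Diagonal representations show that $H_1(M,\partial M;\bZ)=0$, so $H_2(M;\bQ)=0$ by duality. Hence $\mu(S)=0$ for every closed oriented surface $S\subset Y$. Every flat $\SU(2)$--connection on $Y=\partial(M\times[0,1])$ extends to a flat connection on $M\times[0,1]$, so $\cs$ vanishes identically.

A component of a norm-minimizing surface is norm-minimizing. Theorem \ref{thm_cs} therefore shows that the Thurston norm of $Y$ is identically zero. Thus every class in $H_2(Y;\bZ)$ is represented by a union of incompressible tori. We may isotope these tori to meet the incompressible surface $\partial M$ in essential curves. They then meet $M$ in annuli and tori, and the tori are zero in $H_2(M;\bQ)$. Every class in $H_2(M,\partial M;\bZ)$ is the restriction of its double. So $H_2(M,\partial M;\bQ)$ is spanned by annuli, contrary to the hypothesis.
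\end{proof}

We now define the terms in Theorem \ref{thm_tangle}.

\begin{Definition}
A tangle $(M,T,F)$ is \emph{balanced} if $\partial F\neq\emptyset$, the surface $F'$ is connected, $\chi(F)=\chi(F')$, and $T$ meets $F$ and $F'$ in the same number $n\ge 0$ of points.
\end{Definition}

Let $P=\{p_1,\dots,p_n\}$ be a set of interior points of $F$, with disjoint disk neighborhoods $U_j$. Given links $L_1,\dots,L_n\subset S^3$, cut each $L_j$ open at a point and insert the result in $U_j\times[0,1]$ in place of the strand $\{p_j\}\times[0,1]$. This gives a balanced tangle
\begin{equation}\label{eq_local}
\big(F\times[0,1],\ T(L_1,\dots,L_n),\ F\times\{0\}\big).
\end{equation}

\begin{Definition}
A \emph{decorated braid} is a tangle diffeomorphic to \eqref{eq_local}, where each $L_j$ is the unknot, the Hopf link, or a connected sum of Hopf links. When $n=0$, this means a product with $T=\emptyset$.
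\end{Definition}

\begin{proof}[Proof of Theorem \ref{thm_tangle}]
The proof has two steps.

(1) We show that \eqref{eq_local} is rigid if and only if it is a decorated braid. The group of its complement is obtained from $\pi_1(F-P)$ by amalgamating each $\pi_1(S^3-L_j)$ along a meridian $m_j$. Let $\sigma$ be a representation of $\pi_1(F-P)$ with every $\sigma(m_j)$ traceless; these exist because $\partial F\neq\emptyset$. A meridian-traceless extension of $\sigma$ is a choice, for each $j$, of a meridian-traceless representation $\rho_j$ of $\pi_1(S^3-L_j)$ with $\rho_j(m_j)=\sigma(m_j)$.

An abelian $\rho_j$ always exists. It sends all meridians to $\pm\sigma(m_j)$, so it is unique up to signs. If $L_j$ has an irreducible meridian-traceless representation, we can conjugate it to be a choice of $\rho_j$. Conjugating further by the circle through $\sigma(m_j)$ gives infinitely many choices with distinct images in $\SO(3)$. The claim now follows from Theorem \ref{thm_XZ}.

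(2) We show that a rigid balanced tangle has the form \eqref{eq_local}. Let $m=\max(n,1)$. Choose disjoint arcs $\alpha_i$ in $F'-T$ that cut $F'$ into $m$ disks, each meeting $T$ once if $n\ge1$. Let $\Delta_i$ and $\beta_i$ be given by Proposition \ref{prop_disks}, and cut $M$ along the $\Delta_i$.

The surfaces obtained from $F$ and $F'$ have the same Euler characteristic $m$ and the same number $m$ of boundary circles. Neither has a closed component, so $F$ is also cut into $m$ disks. The cut manifold is irreducible and its boundary consists of $m$ spheres, so it is a union of $m$ balls. Give each ball a product structure from its disk in $F$ to its disk in $F'$, in which the copies of the $\Delta_i$ are vertical. Regluing identifies $(M,F)$ with $(F\times[0,1],F\times\{0\})$.

Suppose $n\ge1$. Each ball contains an even number of endpoints of $T$, and exactly one of them is in $F'$. So each of the $n$ disks in $F$ contains at least one, and hence exactly one, of the $n$ points of $T\cap F$. Each ball thus contains one arc of $T$ and possibly some closed components, and the tangle has the form \eqref{eq_local}.

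Suppose $n=0$. Then $T$ lies in a ball, so $\pi_1(M-T)=\pi_1(F)*\pi_1(S^3-T)$. If $T$ were non-empty, conjugating an abelian meridian-traceless representation of the second factor would contradict rigidity.
\end{proof}

It remains to prove Propositions \ref{prop_disks} and \ref{prop_closed} and Theorem \ref{thm_cs}.

\section{Representations from instantons}\label{sec_rep}

This section derives two existence results from the following theorem.

\begin{Theorem}[{\cite[Theorem 3]{KM04}}]\label{thm_KM}
If $Y$ is a closed irreducible $3$--manifold and $w\in H^2(Y;\bZ/2)$, then there is a representation $\rho:\pi_1(Y)\to\SO(3)$ with $w_2(\rho)=w$.
\end{Theorem}

The conclusion also holds for reducible $Y$, provided that $w$ vanishes on every embedded sphere. Indeed, $w$ is then zero on the $S^1\times S^2$ summands. We use the trivial representation on those and apply the theorem to the other prime summands.

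The next proof forces a curve to be traceless by gluing in the product of a punctured torus and a circle. This device is taken from the closures of knot complements in \cite{KM10}.

\begin{Proposition}\label{prop_traceless}
Let $X$ be a $3$--manifold, and let $c_1,\dots,c_m$ be disjoint simple closed curves in $\partial X$, none of which is null-homotopic in $X$. Then some representation $\pi_1(X)\to\SU(2)$ sends every $c_i$ to a traceless matrix.
\end{Proposition}

\begin{proof}
Let $Z$ be the double of $X$. Push the $c_i$ slightly into the second copy of $X$, and let $N_i\cong D^2\times S^1$ be tubular neighborhoods of the resulting knots, framed by $\partial X$. Let $\Theta$ be a torus with one boundary component. Form a closed manifold $Y$ by replacing each $N_i$ with $\Theta\times S^1$, identifying $\partial\Theta$ with $\partial D^2$. The first copy of $X$ is contained in $Y$.

In the $i$th copy of $\Theta\times S^1$, let $h_i$ be the circle factor, and let $a_i,b_i\subset\Theta$ be simple closed curves meeting once. The curve $h_i$ is freely homotopic to $c_i$. Collapsing $\Theta$ to $D^2$ and then folding gives a map $Y\to X$ that takes $h_i$ to $c_i$, so $h_i\neq1$ in $\pi_1(Y)$. There is also a map $Y\to\Theta/\partial\Theta$, given by projection on the $i$th copy and constant elsewhere. It shows that $a_i$ and $b_i$ are linearly independent in $H_1(Y;\bQ)$.

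We claim that $a_i$ has zero intersection number with every embedded sphere in $Y$. Suppose not, and let $\pi_1(Y)$ act on the tree dual to such a sphere. The edge stabilizers are trivial, and $a_i$ translates along an axis. Since $h_i$ commutes with $a_i$, it acts on this axis by a translation, which is non-zero because $h_i\ne1$. Since $b_i$ commutes with $h_i$, it also acts on the axis by a translation. The elements that translate the axis form a cyclic group. This contradicts the independence of $a_i$ and $b_i$.

Let $w\in H^2(Y;\bZ/2)$ be Poincar\'e dual to $\sum a_i$. By the claim, there is a representation $\rho:\pi_1(Y)\to\SO(3)$ with $w_2(\rho)=w$. The class $w$ is non-zero on the torus $b_i\times S^1$, so the lifts of $\rho(b_i)$ and $\rho(h_i)$ to $\SU(2)$ anticommute. A lift of $\rho(h_i)$ is therefore conjugate to its negative, and so is traceless. Finally $w$ vanishes on $X$, so the restriction of $\rho$ to $\pi_1(X)$ lifts to $\SU(2)$. Any such lift has the required property.
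\end{proof}

\begin{Lemma}\label{lem_connected}
If $M$ is irreducible and $\partial M$ is connected, incompressible and of genus $g\geq1$, then $(M,\partial M)$ is not determined.
\end{Lemma}

\begin{proof}
The double $Y$ of $M$ is irreducible. With $\bZ/2$ coefficients, consider the Mayer--Vietoris sequence
$$H^1(M)\oplus H^1(M)\to H^1(\partial M)\to H^2(Y)\to H^2(M)\oplus H^2(M).$$
The image of the first map has dimension $g$, while $H^1(\partial M)$ has dimension $2g$. So there is a non-zero $w\in H^2(Y)$ that vanishes on both copies of $M$. Theorem \ref{thm_KM} gives $\rho:\pi_1(Y)\to\SO(3)$ with $w_2(\rho)=w$.

The restrictions of $\rho$ to the two copies of $M$ agree on $\partial M$. If they were equal, $\rho$ would factor through the folding map $f$, and we would have $w=f^*(w|_M)=0$. Hence they are distinct.
\end{proof}

\section{Topological properties from rigidity}\label{sec_top}

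\subsection{Product disks}\label{sec_disks}

\begin{proof}[Proof of Proposition \ref{prop_disks}]
Let $X$ be the exterior of $T$ in $M$. No meridian of $T$ is null-homotopic in $X$. Otherwise Dehn's lemma would give a sphere meeting $T$ transversely once, and such a sphere cannot bound a ball.

Glue two copies of $(M,T)$ along $F$ by the identity. Let $\hat X$ be the exterior of the doubled $1$--manifold $\hat T$, and let $f:\hat X\to X$ be the folding map. Applying $f$ shows that no meridian of $\hat T$ is null-homotopic in $\hat X$. The two copies of $\alpha_i$ form a simple closed curve $\hat\alpha_i\subset\partial\hat X$.

We claim that $\hat\alpha_i$ is null-homotopic in $\hat X$. If it is not, apply Proposition \ref{prop_traceless} to $\hat\alpha_i$ together with one meridian of each component of $\hat T$. The resulting representation restricts to two meridian-traceless representations $\rho_1,\rho_2$ of $\pi_1(X)$ that agree on $\pi_1(F-T)$. Join the ends of $\alpha_i$ to the base point by paths in $F-T$, to obtain $\gamma\in\pi_1(X)$. The image of $\hat\alpha_i$ is conjugate to $\rho_1(\gamma)\rho_2(\gamma)^{-1}$, so this matrix is traceless. By rigidity it equals $\pm1$, which is a contradiction.

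By Dehn's lemma, the $\hat\alpha_i$ bound embedded disks $E_i\subset\hat X$. After surgery along innermost circles, we may take these disks to be disjoint and transverse to $F$. Since $\hat\alpha_i$ meets $F$ in two points, $E_i\cap F$ consists of one arc $\beta_i$ and some circles. The arc $\beta_i$ cuts off a subdisk of $E_i$ bounded by $\alpha_i\cup\beta_i$. Applying $f$ to this subdisk shows that $\alpha_i\cup\beta_i$ is null-homotopic in $X$.

The curves $\alpha_i\cup\beta_i$ are disjoint simple closed curves in $\partial X$. A second application of Dehn's lemma and innermost circle surgery gives the disks $\Delta_i$.
\end{proof}

\subsection{Incompressible boundary components}\label{sec_closed}

We use the following consequence of Li's theorem that a sufficiently complicated amalgamation is irreducible and $\partial$--irreducible.

\begin{Theorem}[{\cite[Section 1]{Li}}]\label{thm_Li}
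Let $M$ be irreducible with incompressible boundary, and let $\Sigma'$ be a boundary component of positive genus. If $M$ is not $\Sigma'\times[0,1]$, then a handlebody can be glued to $M$ along $\Sigma'$ so that the result is irreducible and has incompressible boundary.
\end{Theorem}

\begin{proof}[Proof of Proposition \ref{prop_closed}]
Suppose the statement fails. Choose a counterexample $(M,\Sigma)$ with as few boundary components as possible. By Lemma \ref{lem_connected}, there are at least two. None is a sphere, because $M$ is irreducible and is not a ball.

First, all of $\partial M$ is incompressible. Suppose $\Delta$ is a compressing disk for a component other than $\Sigma$. If $\Delta$ does not separate $M$, then intersection with $\Delta$ contradicts \eqref{eq_H1}. If it separates, the side $M_1$ that does not contain $\Sigma$ has a boundary component of positive genus, so $b_1(M_1)>0$. Since $H_1(M_1;\bZ)$ is a summand of $H_1(M,\Sigma;\bZ)$, this also contradicts \eqref{eq_H1}.

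Next, \eqref{eq_H1} and duality give $H_2(M,\partial M-\Sigma;\bQ)=0$. So $H_1(\partial M-\Sigma;\bQ)$ injects into $H_1(M;\bQ)$, which is a quotient of $H_1(\Sigma;\bQ)$. Therefore
\begin{equation}\label{eq_genus}
\sum_{\Sigma'\neq\Sigma}g(\Sigma')\le g(\Sigma),
\end{equation}
where the sum runs over the other boundary components.

Fill one of the other components by Theorem \ref{thm_Li}, and call the result $M^+$. The group $\pi_1(M^+)$ is a quotient of $\pi_1(M)$, so $(M^+,\Sigma)$ is determined. By minimality, $M^+\cong\Sigma\times[0,1]$. Thus $\partial M-\Sigma$ consists of a surface of genus $g(\Sigma)$ and another surface of positive genus. This contradicts \eqref{eq_genus}.
\end{proof}

\section{Chern--Simons invariants and the Thurston norm}\label{sec_cs}

This section proves Theorem \ref{thm_cs}. Throughout, $Y$ and $S$ are as in that theorem, and $g\ge2$ is the genus of $S$. Our conventions for Donaldson invariants follow \cite{DK,KM95}.

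\subsection{A non-vanishing Donaldson invariant}

For a closed $4$--manifold $X$ with $H_1(X;\bZ)=0$ and $b^+>1$, let $D^w$ be the Donaldson invariant associated with $w\in H^2(X;\bZ)$. Let $x$ be the point class and let $Q$ be the intersection form.

\begin{Proposition}\label{prop_X}
There is such an $X$ containing $Y$ as a separating hypersurface, with a class $w$ dual to a $(-1)$--sphere disjoint from $Y$, and a monomial $z$ in $x$ and classes of $H_2(X;\bZ)$, such that $D^w(z\,S^k)\neq0$ for infinitely many $k$.
\end{Proposition}

\begin{proof}
By \cite[Theorem 5.5]{Gabai}, $S$ is a leaf of a smooth co-oriented taut foliation of $Y$. We use the construction that Kronheimer and Mrowka give in the proof of Theorem \ref{thm_KM} (see \cite[Proposition 15]{KM04}). It embeds $Y$ as a separating hypersurface in a closed symplectic manifold $X_0$ such that
\begin{enumerate}
\item the symplectic form is positive on the leaves of the foliation;
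\item $H_1(X_0;\bZ)=0$ and $b^+(X_0)>1$;
\item Witten's conjecture holds for $X_0$, by the case of it deduced in \cite{KM04} from work of Feehan and Leness.
\end{enumerate}
By (1), $S$ is a symplectic surface of square zero, so the canonical class evaluates to $2g-2$ on it. The canonical class has non-zero Seiberg--Witten invariant \cite{Taubes}.

Let $X$ be the blow-up of $X_0$ at a point off $Y$, and let $w$ be dual to the exceptional sphere. By (3) and the blow-up formula \cite{KM95},
$$D^w\big((1+x/2)\,e^{h}\big)=e^{Q(h)/2}\sum_K a_K\,e^{K(h)},\qquad h\in H_2(X;\bR).$$
The sum is over finitely many distinct $K\in H^2(X;\bZ)$, each $a_K$ is non-zero, and some $K$ satisfies $K(S)=2g-2$.

Choose an integral class $h$ on which the $K$ take distinct values, and substitute $tS+uh$. The right-hand side becomes
$$\sum_n e^{nt}\,\Phi_n(t,u),\qquad \Phi_n=e^{u^2Q(h)/2+tu\,S\cdot h}\sum_{K(S)=n}a_K\,e^{uK(h)}.$$
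The coefficient of $u^j$ in $\Phi_n$ is a polynomial in $t$. For $n=2g-2$ it is non-zero for some $j$. Since $2g-2\ne0$, the coefficient of $u^j$ in the whole sum is then not a polynomial in $t$. Hence one of $z=h^j$ and $z=xh^j$ has the required property.
\end{proof}

\subsection{Divisors that avoid the flat connections}

Let $W=[-1,1]\times Y$. Let $\tilde{\mathcal B}$ be the space of $L^2_3$ connections on the trivial $\SU(2)$--bundle over $W$, modulo based gauge transformations. The group $\SU(2)$ acts on $\tilde{\mathcal B}$, and the flat connections form a compact invariant subset homeomorphic to $R(Y)$.

Let $\mathcal L\to\tilde{\mathcal B}$ be the equivariant determinant line bundle of the coupled Dirac operators on $\{0\}\times S$, with an invariant metric \cite[Section 5.2]{DK}. It descends to the space of gauge classes of irreducible connections, where its zero divisors represent Donaldson's class of $S$. On $R(Y)$, its rational first Chern class is $\pm\mu(S)$.

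\begin{Lemma}\label{lem_section}
If $\mu(S)=0$, then for some $N\ge1$ the bundle $\mathcal L^{\otimes N}$ has a continuous invariant section $s$ with $|s|=1$ on $R(Y)$.
\end{Lemma}

\begin{proof}
The real algebraic set $R(Y)$ is a finite complex, so some power $\mathcal L^{\otimes N}$ is trivial on it. Let $s_0$ be a unit section there. The action of $\SU(2)$ is given in this trivialization by a cocycle $\SU(2)\times R(Y)\to U(1)$.

Because $\SU(2)$ is simply connected, the cocycle has a unique continuous real lift that vanishes on $\{1\}\times R(Y)$. By uniqueness, this lift is a real cocycle. Averaging over $\SU(2)$ shows that it is a coboundary, so we can change the phase of $s_0$ to make it invariant. Now extend $s_0$ continuously to $\tilde{\mathcal B}$ and average again.
\end{proof}

\subsection{The energy estimate}

We normalize the energy of an anti-self-dual connection $A$ as $\frac1{8\pi^2}\int|F_A|^2$. On the moduli spaces of $X$, the energy $\kappa$ and the dimension $d$ satisfy
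\begin{equation}\label{eq_dim}
d=8\kappa-3(1+b^+(X)).
\end{equation}
On a cylinder $[a,b]\times Y$, the energy is congruent modulo $\bZ$ to the difference of the Chern--Simons invariants of the two ends.

\begin{proof}[Proof of Theorem \ref{thm_cs}]
Suppose that $\mu(S)=0$ and that $\cs$ takes at most three values. Take $X,w,z$ from Proposition \ref{prop_X} and $s$ from Lemma \ref{lem_section}. The invariant $D^w(zS^k)$ is computed on the moduli space of dimension $2k+\deg z$. By \eqref{eq_dim}, this has energy $\kappa=k/4+C$, with $C$ independent of $k$. We may therefore fix $k$ such that
\begin{equation}\label{eq_k}
D^w(zS^k)\neq0,\qquad \kappa<\lfloor k/3\rfloor.
\end{equation}

For each large integer $L$, give $X$ a metric with a cylindrical neck $[0,(k+1)L]\times Y$. Perturb it to a generic metric, with the perturbations tending to zero in $C^\infty$ as $L\to\infty$. Since $w$ vanishes near $Y$, the bundle on the neck is the trivial $\SU(2)$--bundle. Since $w$ is odd on a sphere, the bundle on $X$ has no flat connections. For generic metrics, the anti-self-dual connections in every stratum of the Uhlenbeck compactification are thus irreducible. By unique continuation, they remain irreducible on open subsets.

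For $j=1,\dots,k$, put $W_j=[jL-1,jL+1]\times Y$, and represent the $j$th factor $S$ by $\{jL\}\times S\subset W_j$. Choose a generic smooth section $s_j$ of $\mathcal L^{\otimes N}$ over the irreducible connections on $W_j$, with $|s_j-s|<1/2$ everywhere. Represent the homology classes in $z$ by surfaces in general position that cross the neck in disjoint cylinders, and the point class by a point off the neck.

The $W_j$ are disjoint, so each point of $X$ lies in the supports of at most two surface constraints. The usual dimension count \cite[Section 9.2]{DK} therefore applies. Up to a non-zero factor, $D^w(zS^k)$ is a signed count of the anti-self-dual connections that satisfy the constraints from $z$ and on which every $s_j$ vanishes. By \eqref{eq_k}, there is an anti-self-dual connection $A_L$ of energy $\kappa$ with
\begin{equation}\label{eq_small}
|s(A_L|_{W_j})|<1/2,\qquad j=1,\dots,k.
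\end{equation}

Let $L\to\infty$. The energy of $A_L$ on $[jL-2,jL+2]\times Y$ is bounded away from zero for every $j$. Otherwise Uhlenbeck's theorem would give a subsequence converging on $W_j$, modulo gauge, to a flat connection. Then $|s(A_L|_{W_j})|\to1$, contradicting \eqref{eq_small}.

For $j=0,\dots,k$, the segment $[jL+2,(j+1)L-2]\times Y$ carries energy at most $\kappa$. So it contains a subsegment of length $2$ with energy $O(1/L)$. Let $Y_j$ be the middle slice of this subsegment. After passing to a subsequence, $A_L|_{Y_j}$ converges modulo gauge to a flat connection, with Chern--Simons invariant $\gamma_j$ say. We may also assume that the energy between $Y_{j-1}$ and $Y_j$ converges to a number $e_j$. We have shown that
$$e_j>0,\qquad e_j\equiv\gamma_j-\gamma_{j-1}\pmod\bZ,\qquad \sum_{j=1}^k e_j\le\kappa.$$

Among any four consecutive $\gamma_j$, two are equal. The energy between the corresponding slices tends to a positive integer. So any three consecutive $e_j$ have sum at least $1$, and hence $\kappa\ge\lfloor k/3\rfloor$. This contradicts \eqref{eq_k}.
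\end{proof}

\begin{thebibliography}{KM95}

\bibitem[DK]{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[DS]{DS} A. Daemi and C. Scaduto, \emph{On symplectic aspects of $SU(2)$ character varieties for punctured surfaces}, arXiv:2609.28907.

\bibitem[Flo]{Floer} A. Floer, \emph{Cuplength estimates on Lagrangian intersections}, Comm. Pure Appl. Math. \textbf{42} (1989), 335--356.

\bibitem[FV]{FV} S. Friedl and S. Vidussi, \emph{Twisted Alexander polynomials detect fibered $3$--manifolds}, Ann. of Math. \textbf{173} (2011), 1587--1643.

\bibitem[Gab]{Gabai} D. Gabai, \emph{Foliations and the topology of $3$--manifolds}, J. Differential Geom. \textbf{18} (1983), 445--503.

\bibitem[GL]{GL} S. Ghosh and Z. Li, \emph{Decomposing sutured monopole and instanton Floer homologies}, Selecta Math. \textbf{29} (2023).

\bibitem[Kir]{Kirby} R. Kirby (ed.), \emph{Problems in low-dimensional topology}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

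\bibitem[KM95]{KM95} P. B. Kronheimer and T. S. Mrowka, \emph{Embedded surfaces and the structure of Donaldson's polynomial invariants}, J. Differential Geom. \textbf{41} (1995), 573--734.

\bibitem[KM04]{KM04} P. B. Kronheimer and T. S. Mrowka, \emph{Witten's conjecture and Property P}, Geom. Topol. \textbf{8} (2004), 295--310.

\bibitem[KM10]{KM10} P. B. Kronheimer and T. S. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. \textbf{84} (2010), 301--364.

\bibitem[Li]{Li} T. Li, \emph{Heegaard surfaces and the distance of amalgamation}, Geom. Topol. \textbf{14} (2010), 1871--1919.

\bibitem[LN]{LN} D. D. Long and G. A. Niblo, \emph{Subgroup separability and $3$--manifold groups}, Math. Z. \textbf{207} (1991), 209--215.

\bibitem[LPZ]{LPZ} T. Lidman, J. Pinz\'on-Caicedo and R. Zentner, \emph{Toroidal integer homology three-spheres have irreducible $SU(2)$--representations}, J. Topol. \textbf{16} (2023), 344--367.

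\bibitem[Tau]{Taubes} C. H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994), 809--822.

\bibitem[XZ1]{XZtangle} Y. Xie and B. Zhang, \emph{Instanton Floer homology for sutured manifolds with tangles}, arXiv:1907.00547.

\bibitem[XZ2]{XZ} Y. Xie and B. Zhang, \emph{On meridian-traceless $\SU(2)$--representations of link groups}, arXiv:2104.04839.

\bibitem[Zen]{Zentner} R. Zentner, \emph{Integer homology $3$--spheres admit irreducible representations in $\SL(2,\bC)$}, Duke Math. J. \textbf{167} (2018), 1643--1712.

\end{thebibliography}

\end{document}
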